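\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{prop}{Proposition}
\newtheorem{defin}{Definition}
\newtheorem{thm}{Theorem}
\newtheorem{corol}{Corollary}
\newtheorem{lem}{Lemma}
\newtheorem{rem}{Remark}

\newcommand{\N}{{\mathbb N}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\sph}{{\mathbb S}^2}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\per}{\operatorname{per}}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\ep}{\varepsilon}
\newcommand{\tht}{\theta}
\newcommand{\om}{\omega}

\begin{document}

\title[Intermediate growth in spherical billiards]
{Intermediate growth of complexities and periodic orbits in spherical polygonal billiards}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Geodesic polygon, billiard map, complexity, position complexity, periodic orbits, piecewise isometry}


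\begin{abstract}
We construct convex polygons on the round sphere whose billiard complexity exceeds $\exp(n^c)$ for all large $n$. The same bound holds for the number of families of periodic orbits, and for the position complexity at an interior point. Thus polygonal billiards in positive curvature admit no general polynomial bound, although their growth is known to be subexponential.
\end{abstract}

\maketitle

\section*{Introduction and overview}

Let $P$ be a geodesic polygon in a surface of constant curvature. A billiard orbit in $P$ is {\em regular} if it avoids the corners, and its {\em code} is the sequence of sides that it hits. The {\em complexity} $f_P(n)$ is the number of words of length $n$ occurring in these codes. In the hyperbolic plane it grows exponentially. In the euclidean plane and on the sphere it grows subexponentially \cite{Ka,GT}, and the main question is whether it is bounded by a polynomial. We answer this question for the sphere.

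Gutkin and Rams \cite{GR} gave evidence for a positive answer. They studied the {\em position complexity} $h_z(l)$, which is the number of regular orbits of length $l$ starting at $z$, up to homotopy through such orbits. For every spherical polygon they proved that $h_z(l)=O(l^{1+\ep})$ at almost every $z$. They suggested that bounds of this kind should hold at every point.

Both expectations fail on the sphere. Let $\per_P(n)$ be the number of codes of periodic orbits with at most $n$ segments, counted up to shift. We find a {\em convex} spherical polygon $P$, an interior point $z$, and $c>0$ such that
$$
f_P(n)\ge e^{n^c},\qquad \per_P(n)\ge e^{n^c},\qquad h_z(l)\ge e^{l^c}
$$
for all large $n$ and $l$. The polygon can be taken arbitrarily close to any round disc smaller than a hemisphere. See Theorem~\ref{main_thm}. In particular, there are polygons whose complexity has intermediate growth. See Corollary~\ref{inter_cor}.

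\medskip

Oriented great circles are parametrized by their poles, and a reflection acts on the poles by a rotation. The billiard map is therefore a piecewise isometry of a sphere. We build a piecewise isometry with many itineraries, and then build mirrors that carry it out. Section~\ref{diag} sets up a language of {\em diagrams} for this purpose.

In section~\ref{plane} we work with isometries of the plane. We construct a diagram which reads $K$ digits of its input in a number of steps polynomial in $K$. This requires exponentially small translations. They are given by short words in bounded translations and the rotation by $(3+4i)/5$, and the diagram computes the letters of these words as it runs. The arithmetic behind this is in the Appendix, section~\ref{digits}.

This construction depends on relations in the euclidean group that do not hold in $SO(3)$. In section~\ref{sphere} we replace each translation by the first return of a rotation to a wedge. If the angle of rotation is close to a rational multiple of $\pi$, the return is nearly a translation at a very small scale. A single spherical diagram can then imitate the planar one at infinitely many scales.

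Section~\ref{mirror} shows that every spherical diagram with sufficiently small rotations is a part of the billiard in a convex polygon. Section~\ref{appli} combines these results.

\medskip

We recall the earlier work. Subexponential growth is due to Katok \cite{Ka} in the plane, and to Gutkin and Tabachnikov \cite{GT} on the sphere. For general piecewise isometries of euclidean space see Buzzi \cite{Bu}. Rational euclidean polygons have cubic complexity \cite{Ma,CHT,GT}, and almost every euclidean triangle has complexity $O(\exp(n^{\ep}))$ for every $\ep>0$ \cite{Sc}. The survey \cite{Gu} discusses the conjecture of polynomial growth for euclidean polygons.

Several of our tools are borrowed. Computing with mirrors goes back to \cite{FT,RTY}; see \cite{MR} for planar billiards that simulate Turing machines. Erasing scratch work by running a computation backwards is Bennett's idea \cite{Be}. We rely on the theorem of Hesse, Allender and Barrington \cite{HAB} on integer division. Our use of Liouville parameters is in the spirit of \cite{AK}. Alternating two of them in order to cover all times is a device of Yoccoz, used in \cite{Fa}.

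Our polygons are very special, and we make no attempt to optimize $c$. The construction needs positive curvature and gives no information on the euclidean conjecture. Polynomial growth remains plausible for almost every spherical polygon.

\section{Diagrams of isometries}\label{diag}

We write $\sph\subset\C\times\R$ and set $o=(0,1)$. Central projection identifies the open hemisphere about $o$ with $\C$. Great circles become lines, and rotations about $o$ become multiplications by unimodular numbers. In spherical diagrams we consider only points near $o$, and regard them as complex numbers.

\begin{defin}
A {\em diagram} over $\C$ or $\sph$ is a finite directed graph whose edges $e$ are labelled by orientation preserving isometries $g_e$. Each node is of one of two kinds. A {\em splitter} has one incoming edge, and two outgoing edges marked $+$ and $-$. A {\em merger} has two incoming edges marked $+$ and $-$, and one outgoing edge. Edges may have loose ends, called {\em entries} and {\em exits}. A diagram without loose ends is {\em closed}.
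\end{defin}

A {\em run} consists of consecutive edges $e_1,e_2,\dots$ and points $p_1,p_2,\dots$, where $p_{j+1}=g_{e_j}p_j$, subject to two rules.

\noindent 1. If $e_j$ leaves a splitter with the mark $\pm$, then $\pm\im p_j>0$.

\noindent 2. If $e_j$ enters a merger with the mark $\pm$, then $\pm\im p_{j+1}>0$.

The sequence of edges is the {\em route} of the run. Since the inequalities are strict, a finite run keeps its route under small changes of the labels and of the initial point.

We join an exit to an entry by fusing the two edges and composing their labels. We can make a node test any half-plane $g^{-1}\{\im p>0\}$, by inserting $g$ before it and $g^{-1}$ after it.

The {\em reverse} of a diagram is obtained by reversing its arrows and inverting its labels. This interchanges splitters and mergers, and reverses all runs. Suppose that we join each exit of a diagram to the corresponding entry of its reverse. Then any point that gets through the first half also gets through the second, and comes out unchanged.

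\section{Counting routes in planar diagrams}\label{plane}

\subsection{Programs}\label{prog_sub}
A {\em program} is a graph of the same kind which acts on finitely many {\em registers} with values in $\N=\{0,1,\dots\}$. Its edges carry instructions to increase or decrease a register by one. Each node distinguishes $c=0$ from $c>0$ for some register $c$, in place of the sign of $\im p$. Runs and reverses are defined as before. {\em Scratch} registers are zero before and after their use.

Let $x$ be a register, let $y$ be a scratch register, and let $Q$ be a program that does not use $x$ and preserves the value of $y$. Take a merger whose input $y=0$ is the entry, followed by a splitter whose output $x=0$ is the exit. On the other output execute $Q$, decrease $x$, increase $y$, and go to the input $y>0$ of the merger. This loop executes $Q$ for $y=0,\dots,x-1$, and moves the content of $x$ to $y$. A second loop moves it back.

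Thus we can repeat $Q$ exactly $x$ times. In particular, we can add a register, or a product of two registers, to another register. The reverse programs subtract. Working with a scratch copy of $x$, we may also allow $Q$ to read $x$.

By a {\em formula} we mean an expression whose variables range over $\{0,\dots,n-1\}$, built from the relations $x<y$, $x=y$, $x+y=z$, $xy=z$ by boolean connectives and the quantifiers ``for some $y$'' and ``for more than half of all $y$''. We write $[\varphi]\in\{0,1\}$ for the truth value of $\varphi$.

\begin{lem}\label{formula_lem}
For every formula $\varphi$ there is a program with the following property. Given $n\ge2$ and the free variables of $\varphi$ in registers, it adds $[\varphi]$ to a register $b$, restores all other registers, and takes $n^{O(1)}$ steps.
\begin{proof}
Consider $x<y$. Modify the loop above so that each round first exits if $y=0$, then exits if $x=0$, and otherwise decreases $x,y$ and increases a scratch register tested by the merger. The second exit is taken iff $x<y$ initially. Increase $b$ at this exit, and join both exits to the reverse of the loop. This restores all registers other than $b$.

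For a boolean combination, compute the truth values of its parts in scratch registers. Branch on these values, increase $b$ on the appropriate branches, and merge by the reverse of the branching. Then erase the truth values by the reverse programs. This also covers equality. For a sum or a product, compute it in a scratch register, compare, and erase it.

For a quantifier, loop over $y<n$, adding $[\varphi(y)]$ to a scratch register $w$. Add $[0<w]$ or $[n<2w]$ to $b$, and run the loop in reverse. The time bound follows by induction on the formula.
\end{proof}
\end{lem}

\subsection{Programs as planar diagrams}\label{scheme_sub}
Let $a\ge10$ be an integer. We set
$$
t=\frac{3+4i}5,\qquad \tht=\frac{\arctan(4/3)}{2a},\qquad \tau=e^{i\tht}.
$$
Thus $\tau^{2a}=t$. The integer $a$ will be chosen only in section~\ref{appli}, and it is essential that our graphs do not depend on it.

A {\em scheme} is the graph of a diagram, with each edge labelled by a fixed word in the letters $\tau,\tau^{-1}$ and letters that stand for translations. A choice of $a$ and of the translation vectors turns a scheme into a planar diagram.

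An {\em extended program} has, besides its registers, a {\em datum} $d=\xi+\eta\tau\in\C$, where $\xi,\eta\in\R$. Its edges may add a constant to $d$, or multiply $d$ by $\tau^{\pm2}$. The constants may depend on $a$. Its nodes may test the sign of $\xi$ or of $\eta$.

Let $M\ge2$ be an integer, and set $\mu=(\sin\tht)/20$. We represent the state with registers $c_1,\dots,c_s<M$ and datum $|d|\le5$ by the point
\begin{equation}\label{state_eq}
p=\sum_{j=1}^s c_jM^{j-1}+\mu d.
\end{equation}

\begin{lem}\label{simul_lem}
For every extended program there is a scheme with the following property. For any $a$ and $M$ the translation vectors can be chosen so that the diagram reproduces, via equation~\eqref{state_eq}, all runs of the program along which $c_j<M$ and $|d|\le5$. Each step of the program takes $O(1+\sum c_j)$ edges, uniformly in $a$ and $M$.
\begin{proof}
Write $p=X+Y\tau$ with $X,Y$ real. A scheme can compare $X$ or $Y$ with any constant. The term $\mu d$ changes $X$ and $Y$ by at most $1/4$, so it does not affect comparisons with half-integers. We omit it from the next formula.

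Suppose that
$$
X=\sum_{k\le j}c_kM^{k-1},\qquad Y=\sum_{k>j}c_kM^{s-k}.
$$
Let $L_j$ be the following loop: while $X>M^{j-1}-1/2$, subtract $M^{j-1}$ from $X$ and add $M^{s-j}$ to $Y$. Its merger tests the inequality $Y>M^{s-j}-1/2$, which is false on entry and true after every round. The loop makes $c_j$ rounds, and replaces $j$ by $j-1$ in the formula. Thus the sequence $L=(L_s,\dots,L_1)$ moves all registers from $X$ to $Y$, reversing their order. Let $L'$ be the same sequence with $X$ and $Y$ interchanged.

We now go through the instructions. Changing a register by one and adding a constant to $d$ are translations. To test whether $c_j=0$, run $L_s,\dots,L_{j+1}$, compare $X$ with $M^{j-1}-1/2$, and undo the loops on both branches. The sign of $\eta$ is the sign of $Y$. To test the sign of $\xi$, run $L$, test the sign of $X$, and undo $L$ on both branches. The reverses of these tests serve as mergers.

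Finally, multiply $p$ by $\tau$ and run $L'$. This multiplies $d$ by $\tau$, and returns the registers to $X$ in the opposite order. Doing it twice, we multiply $d$ by $\tau^2$ and restore the registers. The reverse diagram multiplies $d$ by $\tau^{-2}$.
\end{proof}
\end{lem}

\subsection{A scheme with many routes}
We need the following lemma, which is proved in section~\ref{digits}.

\begin{lem}\label{digit_lem}
There are gaussian integers $\be_{k,j}$, where $k\ge1$ and $0\le j\le2k$, such that $|\be_{k,j}|<7$ and
\begin{equation}\label{digit_eq}
\sum_{j=0}^{2k}\be_{k,j}\,t^{j-k}=5^{-k}.
\end{equation}
All initial partial sums in equation~\eqref{digit_eq} have modulus less than $4$. For each $\be\in\Z[i]$ the relation $\be_{k,j}=\be$ is expressed by a formula with the free variable $j$ and with $n=2k+1$.
\end{lem}

\begin{prop}\label{plane_prop}
There exist a scheme with one entry and one exit, and a constant $C\ge1$, with the following property. For any $a$ and $K_0$ the translation vectors can be chosen so that, for each $1\le K\le K_0$, there are $2^K$ real points which reach the exit by distinct routes of at most $(aK)^C$ edges.
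\begin{proof}
We describe an extended program whose first two registers hold $K$ and $a$. It can multiply $d$ by $t^{\pm1}$, by repeating $a$ times the multiplication by $\tau^{\pm2}$.

Let $u\in\{\pm1,\pm\tau\}$, and let $k$ be held in a register. We define a routine $A(u,k)$. First multiply $d$ by $t^k$. Then, for $j=0,\dots,2k$, add $u\be_{k,j}$ to $d$ and multiply $d$ by $t^{-1}$. At the end multiply $d$ by $t^{k+1}$. To add $u\be_{k,j}$ we treat the finitely many possible values $\be$ in turn. We compute $[\be_{k,j}=\be]$ by Lemma~\ref{formula_lem}, add $u\be$ if the result is one, and erase the result. By Lemma~\ref{digit_lem}, the routine adds $u5^{-k}$ to $d$, and $|d|$ never exceeds its initial value by more than $4$.

The main loop performs the following steps for $k=1,\dots,K$.

\noindent 1. Split according to the sign $b=\pm1$ of $\xi$.

\noindent 2. Execute $A(-b,k)$ and $A(b\tau,K+1-k)$.

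\noindent 3. Merge according to the sign of $\eta$, the branch $b$ having the mark $b$.

Start with $d=\sum_{k=1}^Kb_k5^{-k}$, where $b_k=\pm1$ are arbitrary. We claim that after $k$ rounds
$$
\xi=\sum_{j>k}b_j5^{-j},\qquad \eta=\sum_{j\le k}b_j5^{j-K-1}.
$$
Each of these sums, if nonempty, has the sign of its largest term. Hence, by induction, step 1 of round $k$ finds $b=b_k$, step 2 produces the stated values, and step 3 lets the run through. We have $|d|\le5$ throughout. The number of steps and the values of the registers are bounded by a fixed power of $aK$.

Apply Lemma~\ref{simul_lem}, with $M$ larger than this bound for $K=K_0$. Precede the scheme by the translation by $aM$, which loads the second register. The initial points are then the real numbers $K+\mu\sum b_k5^{-k}$. Their routes are distinct, since a route records the outcomes of step 1.
\end{proof}
\end{prop}

\section{Relating planar and spherical diagrams}\label{sphere}

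\subsection{Gates}
Consider the wedge $W=\{p\ne0:|\arg p|<3\tht\}$. It is the intersection of the half-planes $\im(\tau^3p)>0$ and $\im(\tau^{-3}p)<0$. Test the first of them and, if the point is inside, test the second. We obtain a diagram $T$ with one entry and three exits. It does not move points, and one of its exits corresponds to $W$.

Let $\zeta$ be one of the orthonormal vectors $\zeta_1=(1+i)/\sqrt2$, $\zeta_2=(-1+i)/\sqrt2$. Let $R_\al$ be the rotation of $\sph$ by the angle $\al$ about the point $i\tht\zeta$. The orbit of $o$ under these rotations is a circle $O$ of radius less than $\tht$. The velocity at $o$ is $\kappa\zeta$, where $\kappa\ne0$ is real. The line $\R\zeta$ is tangent to $O$ at $o$. It strictly separates $O\setminus\{o\}$ from $\overline W\setminus\{o\}$, since $3\tht<\pi/4$.

The {\em gate} with direction $\zeta$ and angle $\al$ consists of the reverse of $T$, followed by $R_\al$, followed by $T$. The two exits of $T$ that do not correspond to $W$ are joined back to the matching entries of the reverse of $T$. One entry and one exit remain. A point of $W$ that enters the gate is rotated until it first returns to $W$, and then it leaves. Here we assume that it never lands on the two lines bounding $W$.

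\begin{lem}\label{gate_lem}
Fix $a$. Let $q$ be a sufficiently large prime, let $0<l<q$ be an integer, and let $p,\,p+h\zeta\in W$, where $h\in\R$. Set
\begin{equation}\label{angle_eq}
\al=\frac{2\pi l+\ep h/\kappa}{q}.
\end{equation}
Then, as $\ep\to0^+$, a point $\ep p+O(\ep^2)$ passes through the gate in $q$ rounds and leaves at $\ep(p+h\zeta)+O(\ep^2)$. It stays within $3\tht$ of $o$.
\begin{proof}
Each line bounding $W$ meets $O$ in at most one point other than $o$. Such a point has the form $R_{2\pi j/q}\,o$ for at most one prime $q$. Hence, for large $q$, the points $R_{2\pi l/q}^j\,o$, where $0<j<q$, are off these lines and outside $\overline W$. For small $\ep$ the same holds for the first $q-1$ images of our point. Finally, $R_\al^q=R_{\ep h/\kappa}$ moves it by $\ep h\zeta+O(\ep^2)$, and thus takes it into $W$.
\end{proof}
\end{lem}

\subsection{Replacing translations by gates}
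Take the scheme of Proposition~\ref{plane_prop}. Replace each translation letter by two gates, with directions $\zeta_1$ and $\zeta_2$. Replace each letter $\tau^{\pm1}$ by the rotation $\tau^{\pm1}$ about $o$, followed by two such gates. Let $J$ be the number of gates. Assigning to them angles $\al=(\al_1,\dots,\al_J)\in(0,\tht)^J$, we obtain a spherical diagram $D(\al)$.

Its graph depends on neither $a$ nor $\al$. Each of its labels is a product of rotations by angles at most $\tht$, and the number of factors is bounded by an absolute constant.

\begin{prop}\label{sphere_prop}
There is an absolute constant $C_1$ with the following property. Fix $a$, and let $U\subset(0,\tht)^J$ be a nonempty open set. Let $q$ be a prime, sufficiently large in terms of $a$ and $U$. Then for every $K_0$ there is a nonempty open set $U'$, with $\overline{U'}\subset U$, such that the following holds.

For all $\al\in U'$ and $1\le K\le K_0$ there are $2^K$ positive real points which reach the exit of $D(\al)$ by distinct routes of at most $C_1q(aK)^C$ edges. Their runs stay within $3\tht$ of $o$.
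\begin{proof}
For large $q$ the set $U$ contains a point $(2\pi l_j/q)_{j\le J}$ with integers $0<l_j<q$.

Given $K_0$, consider the planar diagram and the finitely many runs provided by Proposition~\ref{plane_prop}. Let $B$ bound the moduli of all points on these runs, including the points between consecutive letters of a label. Conjugate the diagram by the translation $p\mapsto p+\Lambda$, where $\Lambda>0$. The tests at the nodes and the translations do not change. A letter $\tau^{\pm1}$ becomes the multiplication by $\tau^{\pm1}$ followed by the translation by $\Lambda(1-\tau^{\pm1})$.

Split every translation into its components along $\zeta_1$ and $\zeta_2$. These components correspond to the gates of $D(\al)$. Let $h_j$ be the signed length of the component corresponding to the $j$th gate. All points of our runs, including the new intermediate points, lie within $3B+2\tht\Lambda$ of $\Lambda$. Since $2\tht<\sin3\tht$, they lie in $W$ if $\Lambda$ is large. Fix such a $\Lambda$.

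Define $\al_j$ by equation~\eqref{angle_eq} with $l=l_j$ and $h=h_j$. For an initial point $p$ of the conjugated planar diagram, start $D(\al)$ at $\ep p$, which is real and positive. Apply Lemma~\ref{gate_lem} successively along the run. Outside of the gates, the spherical point equals $\ep$ times the planar point, up to $O(\ep^2)$. The inequalities at the nodes are strict. Hence, for small $\ep$, the spherical run follows the planar route and makes $q$ rounds at each passage through a gate.

Fix $\ep$ so small that this holds for all of our runs, and that $\al\in U$. These finitely many runs persist in a neighborhood $U'$ of $\al$.
\end{proof}
\end{prop}

Note that $q$ is chosen before $K_0$. A large $K_0$ makes $U'$ small, but it does not slow down the runs.

\section{Spherical diagrams as billiards in convex polygons}\label{mirror}

\subsection{Coordinates on beams}\label{beam_sub}
The {\em pole} of the oriented great circle through $x\in\sph$ with unit direction $v$ is $x\times v$. To an oriented great circle with pole $y$ we assign its {\em coordinate} relative to $(x,v)$,
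$$
F_{x,v}(y)=\bigl(y\cdot v+i\,y\cdot x,\ y\cdot(x\times v)\bigr)\in\sph .
$$
Circles close to the one defined by $(x,v)$ have coordinates $p$ close to $o$. Changes of coordinates are rotations. We will use three facts, which follow by substitution.

\noindent (i) The sign of $\im p$ tells on which side of the circle $x$ lies. The circle passes through $x\cos s-v\sin s$ iff $p\in e^{is}\R$.

\noindent (ii) Moving $(x,v)$ forward along its geodesic by the distance $\ell$ replaces $p$ by $e^{i\ell}p$.

\noindent (iii) The reflection $\sigma$ in a great circle with pole $\nu$ acts on poles by $H_\nu=-\sigma$, which is the half-turn about $\nu$. If $\sigma x=x$, then the coordinate of the reflected circle relative to $(x,\sigma v)$ is $-p$.

\subsection{Construction of the polygon}

\begin{prop}\label{mirror_prop}
Fix the graph of a closed diagram and one of its splitters. Let $\Delta\subset\sph$ be a round disc of radius $r_0<\pi/2$, and let $\ep>0$. Then there are $m\in\N$ and $\delta>0$ with the following property.

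Label the edges by arbitrary rotations by angles less than $\delta$. Then there is a convex polygon $P$ within Hausdorff distance $\ep$ of $\Delta$, such that every infinite run which starts at the chosen splitter and stays within $\delta$ of $o$ defines a regular billiard orbit in $P$. Moreover, the following claims hold.

\noindent 1. A periodic run with $N$ edges defines a periodic orbit with $mN$ segments.

\noindent 2. If two routes differ within their first $N$ edges, then the codes differ within their first $mN$ letters.

\noindent 3. For $0<s<\delta$ there is an interior point $z\in P$ such that the orbits of all runs starting on the line $e^{is}\R$ begin with a segment through $z$.
\begin{proof}
We first represent each edge by a broken geodesic inscribed in a circle. Then we adjust the lengths, install the mirrors, and perturb them.

\medskip\noindent{\em Step 1. The broken geodesics.}
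Assign to the nodes distinct numbers in $(0,1/2)$. For each edge $e$ choose a function $u_e:[0,1]\to(0,1/2)$ which is affine between consecutive multiples of $1/5$ and constant on $[2/5,3/5]$. We require that $u_e(0)$ and $u_e(1)$ be the numbers of the initial and terminal nodes of $e$. We also require that at each of the points $1/5,2/5,3/5,4/5$ the functions $u_e$ take pairwise distinct values.

Let $m$ be a large odd multiple of $5$, and set $\om=\pi-\pi/m$. As $k$ runs through the residues modulo $m$, the angle $k\om$ runs once through the multiples of $2\pi/m$ modulo $2\pi$. Let $\Gamma$ be the circle concentric with $\Delta$ of a radius $r$ close to $r_0$. For $0\le k\le m$ let $x_{e,k}\in\Gamma$ be the point with longitude
$$
k\om+\frac{2\pi}m\bigl(u_e(k/m)+A_e\chi_k\bigr).
$$
Here $\chi_k=1$ if $k$ is odd and $2m/5<k<3m/5$, and $\chi_k=0$ otherwise. The parameters $r$ and $A_e\in[0,m^{-1/8}]$ will be chosen in Step 2.

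The broken geodesic $x_{e,0},\dots,x_{e,m}$ is the {\em wire} of $e$. Each node corresponds to one point of $\Gamma$, and wires join these points as the edges join the nodes. We call $x_{e,k}$ {\em special} if $k\in\{0,m/5,4m/5,m\}$ or $2m/5\le k\le3m/5$. Our requirements on $u_e$ yield a constant $c_0>0$ such that, for large $m$, a special point is at distance at least $c_0/m$ from all other vertices of the wires. A special point that is not a node occurs for only one pair $(e,k)$.

\medskip\noindent{\em Step 2. The lengths.}
A chord of $\Gamma$ with longitude increment $\varphi$ has length $\lambda(\varphi)$, where $\sin(\lambda/2)=\sin r\,\sin(\varphi/2)$. Thus $\lambda'(\pi)=0$ and $\lambda''(\pi)<0$. The derivative of $\lambda(\om)$ in $r$ tends to $2$ as $m\to\infty$. Hence we can choose $r=r_0+O(1/m)$ so that
$$
m\lambda(\om)\equiv\pi+m^{-3/2}\pmod{2\pi}.
$$
Let $\ell_e$ be the length of the wire of $e$. If $A_e=0$, all increments are $\om+O(m^{-2})$. Since $\lambda'=O(1/m)$ there, we have $\ell_e=m\lambda(\om)+O(m^{-2})$.

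Increasing $A_e$ replaces at least $m/11$ disjoint pairs of increments $\om,\om$ by $\om\pm2\pi A_e/m$. At $A_e=m^{-1/8}$ this shortens the wire by at least a constant times $m^{-5/4}$. By the intermediate value theorem, for large $m$ we can choose $A_e$ so that
\begin{equation}\label{length_eq}
\ell_e\equiv\pi\pmod{2\pi}\qquad\text{for every }e.
\end{equation}

\medskip\noindent{\em Step 3. The mirrors.}
At each inner vertex of a wire take the great circle that reflects the incoming chord into the outgoing one. At a node there are two such pairs of chords, corresponding to the marks $+$ and $-$. They give two distinct great circles $S_+,S_-$. We call all of these circles {\em mirrors}.

The signed angle $\psi$ between a chord and the radius at its endpoint satisfies
$$
\tan\psi=\cot(\varphi/2)/\cos r.
$$
At a vertex that is not special the two increments are equal, so the mirror is tangent to $\Gamma$. At a special vertex they differ by $o(1/m)$, so each mirror there makes an angle $o(1/m)$ with $\Gamma$. By the same formula, it cuts off from $\Gamma$ an arc of length $o(1/m)$.

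Each mirror bounds a closed hemisphere containing the center of $\Delta$. By Step 1, for large $m$ the interior of this hemisphere contains all vertices of the wires, except for the point at which the mirror was placed. Let $P_0$ be the intersection of these hemispheres. It is a convex polygon, and it tends to $\Delta$ as $m\to\infty$. We now fix a large $m$.

Each inner vertex of a wire is interior to a side of $P_0$ lying on its mirror. Each node is a corner, with one side on $S_+$ and one on $S_-$. The chords of the wires are interior to $P_0$, apart from their endpoints.

Consider a chord arriving at a node $x$ with direction $v$, and a nearby great circle with coordinate $p$ relative to $(x,v)$. By (i), this circle leaves $P_0$ through one side of the corner if $\im p>0$, and through the other if $\im p<0$. At a merger the rule is the same for both incoming chords, since both reach $x$ from inside $P_0$.

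We want $\im p>0$ to correspond to $S_+$. If this fails at a splitter, interchange the values $u_e(1/5)$ of its two outgoing edges. If it fails at a merger, interchange the values $u_e(4/5)$ of its two incoming edges. This interchanges $S_+$ and $S_-$ at that node and does not affect the other nodes. The mirrors at the nodes do not depend on the numbers $A_e$, so we may make these interchanges before choosing $A_e$. The estimates above are uniform over the finitely many possible interchanges.

\medskip\noindent{\em Step 4. The labels.}
Suppose that an orbit arrives at a node with a small coordinate $p$, and that at a merger the sign of $\im p$ is the mark of its incoming edge. By Step 3, the orbit continues along the wire of the edge $e$ prescribed by the rules of section~\ref{diag}. It arrives at the next node after $m$ reflections. By (ii), (iii) and equation~\eqref{length_eq}, its coordinate there is $(-1)^me^{i\ell_e}p=p$. Thus $P_0$ carries out the diagram all of whose labels are the identity.

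On each wire choose two consecutive vertices with $2m/5\le k\le3m/5$. Their mirrors are distinct, and are used at no other vertex. Let $\nu_1,\nu_2$ be their poles. If we move these two mirrors, the change of coordinate along $e$ becomes $g'H_{\nu_2}H_{\nu_1}g''$, with fixed rotations $g',g''$.

Let $Z_j$ be an infinitesimal rotation with axis in $\nu_j^\perp$. Replacing $\nu_j$ by $e^{Z_j}\nu_j$ replaces $H_{\nu_2}H_{\nu_1}$ by
$$
H_{\nu_2}\,e^{-2Z_2}e^{2Z_1}H_{\nu_1}.
$$
Since $\nu_1^\perp+\nu_2^\perp=\R^3$, the map $(\nu_1,\nu_2)\mapsto H_{\nu_2}H_{\nu_1}$ is a submersion into $SO(3)$ at our pair of poles. Hence all labels sufficiently close to the identity are obtained by arbitrarily small motions of the chosen mirrors, independently for different edges.

Let $P$ be the resulting polygon. Near the nodes it coincides with $P_0$. By continuity, there is $\delta>0$ such that, for labels with angles less than $\delta$ and coordinates within $\delta$ of $o$, the orbits still follow the wires and hit the interiors of the same sides. Thus runs define regular orbits.

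An oriented great circle contains at most one chord of a convex polygon, which gives claim 1. Two distinct routes first differ at a splitter, where the orbits hit different sides. This gives claim 2. For claim 3, let $(x,v)$ describe the arrival at the chosen splitter, set $z=x\cos s-v\sin s$, and use (i).
\end{proof}
\end{prop}

\section{Lower bounds on complexities for the billiard}\label{appli}

\begin{thm}\label{main_thm}
There is an absolute constant $c>0$ with the following property. Arbitrarily close to any round disc in $\sph$ of radius less than $\pi/2$ there is a convex polygon $P$, with an interior point $z$, such that
$$
f_P(n)\ge e^{n^c},\qquad \per_P(n)\ge e^{n^c},\qquad h_z(l)\ge e^{l^c}
$$
for all sufficiently large $n$ and $l$.
\begin{proof}
Let $E(\al)$ be the rotation $\tau^{-1}$, followed by $D(\al)$, the reverse of $D(\al)$, and the rotation $\tau$. Let $E^*(\al)$ be obtained from $E(\al)$ by conjugating all labels by $p\mapsto-p$ and interchanging all marks. Its runs are the negatives of the runs of $E(\al)$.

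For $\al,\al'\in(0,\tht)^J$ we form a closed diagram with one new splitter and one new merger. Join their ends marked $+$ by $E(\al)$, and their ends marked $-$ by $E^*(\al')$. Join the merger back to the splitter by an edge labelled by the identity.

If a positive real point $p$ gets through $D(\al)$, then the run starting at the new splitter at $\tau p$ is periodic. If $p$ gets through $D(\al')$, the same holds for $-\tau p$.

The graph of this closed diagram does not depend on $a,\al,\al'$. Let $m,\delta$ be given by Proposition~\ref{mirror_prop} for this graph and the new splitter. Fix $a$ so large that $3\tht<\delta$, and that all labels have angles less than $\delta$ for all $\al,\al'\in(0,\tht)^J$.

We now choose $\al$ and $\al'$. We construct nonempty open sets $U_j$ and primes $q_1<q_2<\cdots$, with $q_j$ large enough for $U_j$ in the sense of Proposition~\ref{sphere_prop}. Set $U_1=U_2=(0,\tht)^J$ and choose $q_1,q_2$. Given $U_j,q_j,q_{j+1}$, let $U_{j+2}$ be the set $U'$ that the proposition provides for
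$$
U=U_j,\qquad q=q_j,\qquad K_0=q_{j+1}.
$$
Then choose $q_{j+2}$. Since $\overline{U_{j+2}}\subset U_j$, there is a point $\al$ common to all $U_j$ with odd $j$, and a point $\al'$ common to all $U_j$ with even $j$. Let $P$ be the polygon that Proposition~\ref{mirror_prop} associates with these labels. Let $z$ be the point of its third claim, for $s=\tht$.

Let $n$ be large. Define $j$ by $q_j^2\le n<q_{j+1}^2$, and set $K=\lfloor n^{1/(4C)}\rfloor$. Then $K\le q_{j+1}$, and one of $\al,\al'$ lies in $U_{j+2}$. We obtain $2^K$ periodic runs starting on the line $\tau\R$ and staying within $3\tht$ of $o$. Their periods are $O(q_jK^C)=O(n^{3/4})$, and any two of their routes differ within that many edges.

Hence, for large $n$, there are $2^K$ regular periodic billiard orbits starting at $z$, with at most $n$ segments each, whose codes differ within the first $n$ letters. Each of these codes has at most $n$ shifts. Therefore
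$$
f_P(n)\ge2^K,\qquad \per_P(n)\ge2^K/n.
$$
All chords of $P$ are shorter than $\pi$. Thus an orbit of length $l\ge\pi n$ has at least $n$ reflections, and the first $n$ letters of its code are preserved by homotopies through regular orbits. It follows that $h_z(l)\ge2^K$ for $l\ge\pi n$. The theorem holds with $c=1/(5C)$.
\end{proof}
\end{thm}

Gutkin and Tabachnikov call a spherical polygon {\em admissible} if its union with its reflection in any side lies in an open hemisphere. They prove that $\log f_P(n)=o(n)$ for such polygons \cite{GT}.

\begin{corol}\label{inter_cor}
There are convex spherical polygons of arbitrarily small diameter for which $f_P(n)$ and $\per_P(n)$ grow faster than every polynomial and slower than every exponential.
\begin{proof}
Apply Theorem~\ref{main_thm} to a small disc. A polygon of diameter less than $\pi/2$ is admissible, and $\per_P(n)\le\sum_{k\le n}f_P(k)$.
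\end{proof}
\end{corol}

\begin{rem}
{\em The product of the labels along each of our periodic runs is the identity. Hence each periodic code that we have counted belongs to an open set of periodic orbits in the phase space.}
\end{rem}

\section{Appendix: Short expansions of small numbers}\label{digits}

We prove Lemma~\ref{digit_lem}. Set $\ga=2+i$, so that $t=\ga/\bar\ga$ and $\ga\bar\ga=5$. We have
$$
\bar\ga+1=3-i=(1-i)\ga.
$$
Thus $\ga$ and $\bar\ga$ are coprime in $\Z[i]$. Fix $k$, and set $N=2k$. The gaussian integer
$$
w=\frac{1-(3-i)^N}{\bar\ga}
$$
is inverse to $\bar\ga$ modulo $\ga^N$. Set $S_0=0$, $S_{N+1}=1$, and
$$
S_j=w^{N+1-j}-\ga^j\left\lfloor w^{N+1-j}\,\bar\ga^{\,j}/5^j\right\rfloor,\qquad 1\le j\le N.
$$
Here the integer part is taken of the real and imaginary parts separately. For $0\le j\le N+1$ we have
$$
|S_j|\le\sqrt2\,|\ga|^j,\qquad \bar\ga^{\,N+1-j}S_j\equiv1\pmod{\ga^j}.
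$$
Hence $\ga^j$ divides $\bar\ga^{\,N-j}(S_{j+1}-\bar\ga S_j)$ for $0\le j\le N$. Therefore
$$
\be_{k,j}=(S_{j+1}-\bar\ga S_j)/\ga^j
$$
is a gaussian integer, and $|\be_{k,j}|\le2\sqrt{10}<7$. The partial sums telescope:
$$
\sum_{l<j}\be_{k,l}\,t^l=S_j\,\bar\ga^{\,1-j}.
$$
Their moduli are at most $\sqrt{10}<4$. For $j=N+1$ the sum equals $\bar\ga^{-2k}=t^k5^{-k}$. This is equation~\eqref{digit_eq}.

It remains to express the digits by formulas. We use the following results on the complexity class known as DLOGTIME-uniform $\mathrm{TC}^0$.

\noindent 1. The functions in this class are closed under composition, and under applying a function in parallel to polynomially many arguments. They include the sum and the product of a list of binary integers, and integer division. For products and division this is the main theorem of \cite{HAB}.

\noindent 2. A property of binary strings of length $n$ belongs to this class iff it is expressed by a formula in the sense of section~\ref{prog_sub}, with the additional relation ``the bit in position $x$ is one''. See \cite{BIS,HAB}, and \cite{Im} for the equivalence of the usual bit predicate with addition and multiplication.

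Encode $k,j$ by the string of length $n=2k+1$ that consists of $j$ ones followed by zeros. The definition of $\be_{k,j}$ involves a fixed number of additions, multiplications, integer divisions, and powers of gaussian integers with exponents at most $n$. All numbers have $O(n^2)$ bits. The binomial formula, with its coefficients written as quotients of factorials, reduces the powers to the operations in the first result.

Hence the property $\be_{k,j}=\be$ belongs to uniform $\mathrm{TC}^0$, and the second result provides a formula. For our strings the additional relation is simply $x<j$. This completes the proof of Lemma~\ref{digit_lem}.

\end{document}
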